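\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\iI}{\mathcal{I}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\qQ}{\mathcal{Q}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\tT}{\mathcal{T}}
\newcommand{\uU}{\mathcal{U}}
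\newcommand{\fg}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ups}{\Upsilon}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Driven diffusive systems with general smoothing mechanism: Gaussian fluctuations and long-range correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study stochastic conservation laws on $\Z^d$, $d\ge3$, with conservative noise, a general finite range smoothing mechanism, and a general flux of small but fixed strength. No fluctuation-dissipation relation is imposed, so the invariant measure is not explicit. We prove that the stationary fluctuations converge to a linear stochastic heat equation, and that the covariance is pointwise asymptotic to a quadrupole of order $|x|^{-d}$. When an equilibrium model with exponentially decaying correlations is driven in one direction, we compute the amplitude of the quadrupole to leading order. It involves the whole symbol of the smoothing mechanism and all Hermite coefficients of the flux, and it is generically non-zero.
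\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}

A driven diffusive system with one conserved density is modelled by the equation
\begin{equation}\label{eq:formal}
\partial_t\eta=\mathcal L\eta-\beta\,\nabla\cdot F(\eta)+\nabla\cdot\xi\;,
\end{equation}
where $\mathcal L$ is a smoothing operator that behaves like the Laplacian at low frequencies, $F$ is the flux, and $\xi$ is a random current. There are two classical predictions about its stationary state. The first is that for $d\ge3$ the large scale fluctuations solve a linear equation, with an effective diffusivity $D$ and an effective noise covariance $\Sigma$ \cite{BKS85}. The second, due to Garrido, Lebowitz, Maes and Spohn \cite{GLMS90} and to Grinstein, Lee and Sachdev \cite{GLS90}, is that away from equilibrium $\Sigma$ is generically not a multiple of $D$. Correlations should then decay like $|x|^{-d}$, even far from any critical point.

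The first prediction has been proved for models built to preserve a product measure or white noise, in which the second phenomenon cannot occur. The case of a non-explicit invariant measure is listed as an open problem in \cite[Section~1.2]{CGT24}. We prove both predictions, at weak coupling, for the lattice version
\begin{equation}\label{eq:main}
\eta_{t+1}(x)=\sum_{\ell\in\nN}\Big[p(\ell)\,\eta_t(x-\ell)+\beta F_\ell\big(\eta_t(x-\ell)\big)\Big]+\nabla^*\!\cdot(\sigma\xi_{t+1})(x)\;,\qquad (t,x)\in\Z\times\Z^d\;,
\end{equation}
of \eqref{eq:formal}. Here the $\xi_t(x)$ are independent standard Gaussian vectors in $\R^d$, and $\nabla^*$ is the adjoint of the lattice gradient $\nabla_ig(x)=g(x+e_i)-g(x)$.

\begin{assumption}\label{as:main}
The dimension is $d\ge3$, and the following hold.
\begin{enumerate}
\item $p$ is a probability on $\Z^d$ whose support $\nN$ is finite and contains $0,\pm e_1,\dots,\pm e_d$. Its covariance matrix is denoted by $D_0$.
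\item The functions $F_\ell\in C^2(\R)$ satisfy $\sum_\ell F_\ell=0$ and $|F_\ell'|,|F_\ell''|\le1$.
\item $\sigma$ is an invertible $d\times d$ matrix. We write $\Sigma_0=\sigma\sigma^T$.
\end{enumerate}
\end{assumption}

Given positive definite matrices $D$ and $\Sigma$, let $\uU$ be the centred stationary solution to
\begin{equation}\label{eq:SHE}
\partial_t\uU=\tfrac12\nabla\cdot D\nabla\uU+\nabla\cdot\Sigma^{1/2}\dot W\;,
\end{equation}
where $\dot W$ is a vector valued space-time white noise. Its covariance $\cC(t,x)$ has spatial Fourier transform $\frac{k\cdot\Sigma k}{k\cdot Dk}e^{-|t|k\cdot Dk/2}$. For $x\ne0$ and $r^2=x\cdot D^{-1}x$, this gives
\begin{equation}\label{eq:quadrupole}
\cC(0,x)=\frac{\tr(\Sigma D^{-1})\,r^2-d\;(D^{-1}x)\cdot\Sigma D^{-1}x}{|S^{d-1}|\sqrt{\det D}\;r^{d+2}}\;,
\end{equation}
which vanishes identically if and only if $\Sigma$ is a multiple of $D$.

\begin{thm}\label{th:main}
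Under Assumption~\ref{as:main}, there is $\beta_0=\beta_0(p,\sigma)>0$ such that the following hold for all $\beta\in[0,\beta_0]$ and all densities $\rho\in\R$.
\begin{enumerate}
\item The solution to \eqref{eq:main} started from the constant $\rho$ at time $s$ converges pointwise in $L^2$, as $s\to-\infty$, to a space-time stationary solution $\eta$. The law of $\eta_0$ is the only invariant measure that is translation invariant and ergodic, with integrable one-site marginal of mean $\rho$.
\item There are $v\in\R^d$ and positive definite matrices $D,\Sigma$ such that the fields
\[
\eps^{d/2}\sum_x\varphi\big(\eps(x-vT)\big)\big(\eta_T(x)-\rho\big)\;,\qquad T=\lfloor t/\eps^2\rfloor\;,
\]
indexed by $t\in\R$ and $\varphi\in C_c^\infty(\R^d)$, converge as $\eps\to0$ to $\uU(t,\varphi)$ in finite dimensional distributions.
\item As $|t|+|x|\to\infty$,
\begin{equation}\label{eq:cov_main}
\cov\big(\eta_0(0),\eta_t(x)\big)=\cC(t,x-vt)+o\Big(\big(|t|^{1/2}+|x-vt|\big)^{-d}\Big)\;.
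\end{equation}
\item $D\to D_0$ and $\Sigma\to\Sigma_0$ as $\beta\to0$, uniformly in $(F_\ell)$ and $\rho$.
\end{enumerate}
\end{thm}

\begin{proof}
We assemble the theorem from the results of Section~\ref{sec:convergence}. Replacing $F_\ell$ by $F_\ell(\rho+\cdot)$, we may take $\rho=0$, and we do so in the rest of the article. The first item is Proposition~\ref{pr:stationary}. Theorem~\ref{th:objects} provides $v$, a matrix $D\ge D_0/2$, and a stationary matrix field $\Psi$ with mean $\id$. We define $\Sigma$ by \eqref{eq:Sigma}, and Lemma~\ref{le:gauss}(3) gives $\Sigma\ge\Sigma_0$. The second and third items are then Propositions~\ref{pr:clt} and~\ref{pr:cov}. Finally, $D$ and $\Psi$ are the limits of the quantities $V_n/n$ and $\Psi_n$ in Theorem~\ref{th:objects}, at rates that do not depend on $\beta$ or $(F_\ell)$. For fixed $n$, these quantities are $D_0+O(\beta)$ and $\id+O(\beta)$. This gives the last item.
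\end{proof}

In particular, if $\Sigma_0$ is not a multiple of $D_0$, then the correlations are of order $|x|^{-d}$ for all small $\beta$. The more delicate situation is that of the driven lattice gas \cite{KLS84}. There the undriven model is in equilibrium, and any long-range correlation has to be created by the non-linearity. The corresponding case of \eqref{eq:main} is
\begin{equation}\label{eq:driven}
\eta_{t+1}-\eta_t=-\qQ(-\Delta)\eta_t-\frac\beta2\Big[F\big(\eta_t(\cdot+e_1)\big)-F\big(\eta_t(\cdot-e_1)\big)\Big]+\nabla^*\!\cdot\xi_{t+1}\;,
\end{equation}
that is, $\sigma=\id$, $F_{\pm e_1}=\pm F/2$, and $F_\ell=0$ otherwise. Here $\Delta$ is the lattice Laplacian, and $\qQ$ is a polynomial such that the kernel $p$ of $1-\qQ(-\Delta)$ satisfies Assumption~\ref{as:main}. Thus $\qQ(0)=0$, and $D_0=\nu\id$ with $\nu=2\qQ'(0)$.

At $\beta=0$, the stationary solution is Gaussian and reversible, with covariance
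\begin{equation}\label{eq:K}
K(t,x)=\int_{[-\pi,\pi]^d}\frac{\lambda\,(1-\qQ(\lambda))^{|t|}}{\qQ(\lambda)\,(2-\qQ(\lambda))}\,e^{ik\cdot x}\frac{{\rm d}k}{(2\pi)^d}\;,\qquad\lambda=2\sum_i(1-\cos k_i)\;.
\end{equation}
The integrand is analytic in $k$, so $K(0,x)$ decays exponentially. Let $p_t=p^{*t}$, and for $j\ge2$ set
\begin{equation}\label{eq:Ups_j}
\Ups_j=\sum_{t\in\Z,\,x}K(t,x)^j-\frac j\nu\sum_{t\ge1,\,x}x_1\big(p_{t-1}(x-e_1)-p_{t-1}(x+e_1)\big)K(t,x)^{j-1}\;.
\end{equation}

\begin{thm}\label{th:driven}
Consider \eqref{eq:driven} at density $0$, with $F\in C^2$ even and $|F'|,|F''|\le1$. Then $D$ and $\Sigma$ are diagonal, $D_{ii}=\nu$ and $\Sigma_{ii}=1$ for $i\ge2$, and
\begin{equation}\label{eq:Ups}
\Sigma_{11}-\frac{D_{11}}\nu=\Ups\beta^2+o(\beta^2)\;,\qquad\Ups=\sum_{j\ge2}\frac{\big((F*\mu)^{(j)}(0)\big)^2}{j!}\,\Ups_j\;,
\end{equation}
where $\mu$ is the centred Gaussian law of variance $K(0,0)$. Consequently, uniformly in $x\neq0$,
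\[
|x|^d\,\cC(0,x)=\frac{\Ups\beta^2}{\nu|S^{d-1}|}\Big(1-\frac{d\,x_1^2}{|x|^2}\Big)+o(\beta^2)\;.
\]
For every $\qQ$, the set of admissible $F$ with $\Ups\ne0$ is open and dense for $\|F'\|_\infty+\|F''\|_\infty$. It contains $F(u)=\omega^{-2}\cos(\omega u)$ for all large $\omega$.
\end{thm}

For such $F$, an arbitrarily weak drive turns exponentially decaying correlations into correlations that are not absolutely summable.

\begin{eg}\label{eg:Burgers}
Take $\qQ(\lambda)=\nu\lambda/2$. We show in Section~\ref{sec:nonzero} that $\Ups_2>0$ for small $\nu$, and that $\Ups$ is a continuous quadratic form on even functions in $L^2(\mu)$. Hence $\Ups>0$ whenever a multiple of $F$ is close enough to $u^2$ in $L^2(\mu)$. This includes the Burgers flux, cut off at large densities.
\end{eg}

\begin{rmk}
Let us make the scope of the results precise.
\begin{enumerate}
\item The coupling is small, but it does not depend on $\eps$. We have no result for large $\beta$.
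\item Theorem~\ref{th:main} needs no symmetry of $p$, no convexity or parity of $F_\ell$, and no relation between $p$ and $\sigma$.
\item Positivity of $p$ and the bound on $F'_\ell$ make the dynamics order preserving, and hence an $\ell^1$ contraction. This and the Gaussianity of the noise are essential to the proof. In particular, the lattice gas of \cite{KLS84} itself is not covered.
\item The case $d=2$ is not covered. Driven systems are expected to be superdiffusive there \cite{BKS85}.
\end{enumerate}
\end{rmk}

\subsection{Motivation and related works}

\subsubsection{Weak universality and the smoothing mechanism}

Hairer and Quastel \cite{HQ18} found that formally irrelevant terms of a non-linearity change the constants of a scaling limit. Erhard and Xu \cite{EX20} showed, for $\Phi^4_3$, that the same is true of the higher order part of the smoothing operator. That part disappears under rescaling. However, it fixes the law of the microscopic field, and the limit sees the derivatives of the non-linearity averaged against this law.

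Their observation has a counterpart for a conservative equation. There are then two effective matrices, and a general smoothing mechanism gives no reason for them to be renormalised in the same proportion. Formula \eqref{eq:Ups} is the analogue of the coupling constant of \cite{EX20}. Here it decides the rate at which correlations decay.

\subsubsection{Fluctuations and correlations out of equilibrium}

Gaussian fluctuations in $d\ge3$ were proved for the asymmetric exclusion process in \cite{CLO01}, building on \cite{LY97}. The closest work to ours is that of Cannizzaro, Gubinelli and Toninelli \cite{CGT24}. They treat the stochastic Burgers equation at any coupling, with a regularisation chosen to preserve white noise, and ask about general non-linearities and non-explicit invariant measures. See \cite{CKM26} for a class of driven systems in the critical dimension. Non-explicit invariant measures for conservation laws on the line are studied in \cite{DDGLR23}.

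The evidence for generic long-range correlations comes from simulations, formal expansions and linear Langevin equations \cite{ZWLV88,GLMS90,GLS90,MR91}. To our knowledge, they have not been proved before for a translation invariant conservative model whose correlation functions satisfy no closed equation.

\subsubsection{Origin of the tools}

Since \eqref{eq:formal} is supercritical, the pathwise theory used in \cite{EX20} is not available, and we turn to homogenisation. Combining Gaussian sensitivity estimates with Green functions goes back to \cite{NS97,GO11}. Our formula for $\Sigma$, and the passage from a two-scale expansion to covariance asymptotics, are modelled on \cite{MO16}. Induction over scales for walks in weakly random environments is due to \cite{BK91,SZ06}, and deducing regularity from homogenisation is the idea of \cite{AL87}.

The additional difficulty here is that the environment is the unknown solution, whose mixing is not given in advance. We handle this by comparing the noise to a nearby typical configuration, as is done for polymers in \cite{CH02}. The comparison rests on a deterministic estimate whose proof is in the spirit of the induction on energy of \cite{Bou99}.

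\subsection{Structure of the article}

Section~\ref{sec:setup} explains the strategy and introduces the linearised dynamics. Section~\ref{sec:stability} contains the deterministic stability estimate. In Section~\ref{sec:green} we use it to bound the Green function uniformly in time. Section~\ref{sec:convergence} completes the proof of Theorem~\ref{th:main}, and Section~\ref{sec:second} proves Theorem~\ref{th:driven}. The standard results that we use are stated in the appendix.

\subsection{Notations}

Space-time points are written $u=(s,y)$ and $z=(t,x)$. We write $\|\cdot\|_r$ for $\ell^r$ norms in space or space-time, and $\|\cdot\|_{L^r}$ for moments under the law $\P$ of the noise. The gradient with respect to $\xi(u)\in\R^d$ is $\partial_u$. If $\tilde\xi$ is an independent copy of $\xi$ and $Z=Z(\xi)$, then $Z^\theta=Z(\theta\xi+\sqrt{1-\theta^2}\,\tilde\xi)$.

We set $R_0=\max_{\nN}|\ell|$ and $\osc_r(g)=\sup_{|x-x'|\le r}|g(x)-g(x')|$. A rectangle is a product of possibly unbounded intervals, and $\disc(\mu,\mu')$ is the supremum of $|\mu(A)-\mu'(A)|$ over rectangles $A$. Constants $C$ and $c$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $d$, $p$ and $\sigma$ unless stated otherwise.

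\section{Setting up the proof}\label{sec:setup}

\subsection{Heuristic explanation}

A small mass added to a solution is transported by a random walk, the analogue of a second class particle, whose jump probabilities depend on $\eta$. Let $G$ be its Green function. Changing the noise at $u$ adds a dipole, so it changes $\eta(z)$ by $\nabla G(u,z)$. If the walk is diffusive, then $\eta$ decorrelates. Conversely, if $\eta$ decorrelates and $d\ge3$, then the walk should be diffusive.

We turn this circle into an induction on time. The obstacle is that each turn loses moments, and small $\beta$ does not compensate for this. To regain them, we use that with very high probability the noise is within $\ell^2$ distance $\log n$ of a typical configuration. We prove that such a perturbation changes the solution by at most a small power of $n$ in space-time $\ell^4$. In $d\ge3$, a walk of length $n$ hardly sees this change.

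Homogenisation then gives $\nabla G(u,z)\approx-m(z)\Psi(u)\nabla\Gamma(z-u)$. Here $\Gamma$ is a heat kernel, and $m$ and $\Psi$ are stationary fields which carry the microscopic details. Inserting this expansion into the Gaussian covariance identity yields \eqref{eq:SHE} and \eqref{eq:cov_main}.

\subsection{Definition of the stochastic objects}

We always assume $\beta\le\frac12\min_\nN p$. For a solution $\eta$, set
\[
a_\ell(z)=p(\ell)+\beta F_\ell'(\eta(z))\;,\qquad\text{so that}\quad a_\ell\ge\tfrac12p(\ell)\;,\quad\sum_\ell a_\ell=1\;,\quad|a_\ell-p(\ell)|\le\beta\;.
\]
Let $X$ be the walk which jumps from $z$ to $z+(1,\ell)$ with probability $a_\ell(z)$. Write $E_u$ for its expectation when started from $u$, and $G(u,z)=P_{s,t}(y,x)$ for its transition probabilities, with $G=0$ if $t<s$. In $\nabla G$, the lattice gradient acts on $y$. Differentiating \eqref{eq:main} gives, for $u$ later than the initial time,
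\begin{equation}\label{eq:Malliavin}
\partial_u\eta(z)=\sigma^T\nabla G(u,z)\;.
\end{equation}
If $\eta'$ and $\eta'+w$ are solutions with noises $\xi'$ and $\xi'+f$, then
\begin{equation}\label{eq:difference}
w_{t+1}(x)=\sum_\ell(\bar a_\ell w)(t,x-\ell)+\nabla^*\!\cdot(\sigma f_{t+1})(x)\;,\qquad\bar a_\ell=p(\ell)+\beta\int_0^1F'_\ell(\eta'+\theta w)\,{\rm d}\theta\;.
\end{equation}
The $\bar a_\ell$ are again jump probabilities, so
\begin{equation}\label{eq:contraction}
\|w_{t+1}\|_1\le\|w_t\|_1+C\|f_{t+1}\|_1\;.
\end{equation}

Let $\bar P_{s,t}=\E P_{s,t}(0,\cdot)$ be the averaged law of the displacement, with mean $b_{s,t}$ and covariance $V_{s,t}$. Let $\Gamma_{s,t}$ be the Gaussian density with these parameters. By restriction, we also regard it as a measure on $\Z^d$. Finally, set
\begin{equation}\label{eq:objects}
m_n(z)=\sum_yG\big((t-n,y),z\big)\;,\qquad\phi_n(u)=E_uX_{s+n}-y\;,\qquad(\Psi_n)_{ij}=\delta_{ij}+\nabla_i\phi_n^j\;.
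\end{equation}
The random solutions below are translation invariant in law, so that $\E m_n=1$ and $\E\Psi_n=\id$.

\subsection{Admissible kernels and exponents}

\begin{defn}
A family of functions $\fg^j_{s,t}:\Z^d\to[0,\infty)$, $j\in\{0,1\}$, is $\Theta$-admissible if, with $k=t-s+1$,
\[
\|\fg^j_{s,t}\|_1+k^{d/2}\|\fg^j_{s,t}\|_\infty\le\Theta\,k^{\frac1{100}-\frac j2}\;.
\]
\end{defn}

Since $d\ge3$, interpolation then gives
\begin{equation}\label{eq:interpolation}
\|\fg^j_{s,t}\|_r\le\Theta\,k^{\frac1{100}-\frac j2-\frac32(1-\frac1r)}\;,\qquad 1\le r\le\infty\;.
\end{equation}
We fix the exponents
\[
\gamma=\frac1{300}\;,\qquad\alpha=\frac\gamma{30}\;,\qquad\kappa=\frac\alpha{8d^2}\;,\qquad\delta=\frac\kappa{1000d}\;.
\]
We also fix a large integer $q=q(d)$, and put $\Lambda=q^{3/2}/4$. What matters is that $\Lambda/q$ is large. The remaining parameters $M$, $n_0$ and $\beta_0$ will be chosen in this order.

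\section{Stability theory}\label{sec:stability}

This section is deterministic. Let $I$ be a finite interval of times, and let $f$ be finitely supported in $I\times\Z^d$. Let $\eta'$ and $\eta=\eta'+w$ be solutions with noises $\xi'$ and $\xi'+f$ which agree before $I$. Objects built from $\eta'$ carry a prime.

Let $U=I\times U_0$, where $U_0$ contains all sites within distance $R_0(|I|+2)$ of the spatial support of $f$. During $I$, all perturbations below are supported in $U$, and space-time norms are taken over $U$. We assume that, for some $\Theta$-admissible family with $\Theta\ge1$,
\begin{equation}\label{eq:background}
|\nabla^jG'(u,z)|\le\fg^j_{s,t}(x-y)\;,\qquad u,z\in U\;,\quad s\le t\;,\quad j\in\{0,1\}\;.
\end{equation}

\subsection{A polynomial bound for large perturbations}

\begin{thm}\label{th:stability}
There is a constant $C_0$ such that $\|w\|_4\le Y^{200}$, where $Y=\lceil C_0\Theta(1+\|f\|_2)\rceil$.
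\end{thm}

\begin{proof}
We take $C_0$ so large that $Y\ge100$ and $Y$ dominates each constant $C\Theta$ below. Put $\epsilon=Y^{-2}$.

\medskip\noindent\textit{Step 1. Linear estimates.}
Define
\[
\iI\bj(z)=\sum_u\nabla G'(u,z)\cdot\bj(u)\;,\qquad\sS_rh(z)=\sum_yh(y)\,G'\big((r,y),z\big)\;.
\]
Apply Young's inequality, first in space and then in time, with the kernel in $\ell^{60/47}$. By \eqref{eq:interpolation}, $\|\fg^1_{s,t}\|_{60/47}\le\Theta k^{-0.815}$, and $0.815>47/60$. Also, $\|\fg^0_{s,t}\|_4\le\Theta k^{-1}$. Hence
\begin{equation}\label{eq:linear}
\|\iI\bj\|_4\le C\Theta\|\bj\|_{15/7}\le C\Theta\|\bj\|_2\;,\qquad\|\one_{t\ge r+R}\,\sS_rh\|_4\le Y(1+R)^{-3/4}\|h\|_1\;.
\end{equation}
Since $\sum_\ell(\bar a_\ell-a'_\ell)=0$, the error made on replacing $\bar a$ by $a'$ in \eqref{eq:difference} has the form $\nabla^*\!\cdot\bj_{t+1}$. Indeed, we can send the mass $(\bar a_\ell-a_\ell')w$ along a shortest lattice path with displacement $\ell$. The resulting current satisfies
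\begin{equation}\label{eq:current}
\|\bj_{t+1}\|_2\lesssim\big\||\bar a-a'|(t,\cdot)\,w_t\big\|_2\;.
\end{equation}

\medskip\noindent\textit{Step 2. The small values of $f$.}
Let $\bar f=f\one_{|f|\le Y^{-75}}$, and let $\bar w$ be the perturbation caused by $\bar f$ alone. We have $\|\bar f\|_{15/7}\le Y^{-5}\|f\|_2^{14/15}\le Y^{-4}$, and $\bar w=\iI(\sigma\bar f+\bj)$ with $|\bar a-a'|\le|\bar w|$. Therefore
\[
\|\bar w\one_{t\le r+1}\|_4\le Y^{-3}+Y\|\bar w\one_{t\le r}\|_4^2\;.
\]
Induction on $r$ gives $\|\bar w\|_4\le\epsilon$.

The remainder $f-\bar f$ is supported on at most $Y^{152}$ points, and its $\ell^1$ norm is at most $Y^{77}$. By \eqref{eq:contraction},
\begin{equation}\label{eq:mass}
\sup_t\|w_t-\bar w_t\|_1\le Y^{78}\;.
\end{equation}

\medskip\noindent\textit{Step 3. Dispersed data.}
Suppose that $\eta'+\bar w+h$ solves the equation with noise $\xi'+\bar f$ from time $r$ on, and that $\|h_r\|_1\le Y^{78}$. Let $R=Y^{110}$. We claim that
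\begin{equation}\label{eq:small_data}
\|\sS_rh_r\|_4\le2\epsilon\qquad\Longrightarrow\qquad\|h\one_{t\ge r}\|_4\le3\epsilon\quad\text{and}\quad\|\sS_{r+R}h_{r+R}\|_4\le\epsilon\;.
\end{equation}
Indeed, for $t\ge r$ we have $h=\sS_rh_r+\iI\bj$. Here $\bj$ lives at times after $r$, and obeys \eqref{eq:current} with $h$ in place of $w$ and $|\bar a-a'|\le|\bar w|+|h|$. As long as the $\ell^4$ norm of $h$ is at most $3\epsilon$, the norm of $\iI\bj$ up to the next time step is at most $12Y\epsilon^2\le\epsilon/2$. Induction on time gives the first bound. For $t\ge r+R$, we have
\[
\sS_{r+R}h_{r+R}=\sS_rh_r+\iI(\bj\one_{s\le r+R})\;.
\]
By \eqref{eq:linear}, its norm is at most $Y^{79}R^{-3/4}+\epsilon/2\le\epsilon$.

\medskip\noindent\textit{Step 4. Adding the mass in small pieces.}
Let $r$ be a time at which $f-\bar f$ does not vanish, and let $J=Y^{81}$. For $0\le i\le J$, let $h^i$ be the perturbation of Step~3 with initial value $h^i_r=\frac iJ(w_r-\bar w_r)$. By \eqref{eq:contraction} and \eqref{eq:mass}, for all $t\ge r$,
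\[
\|h_t^i\|_1\le Y^{78}\;,\qquad\|\sS_t(h^{i+1}_t-h^i_t)\|_4\le Y\cdot Y^{78}/J=\epsilon\;.
\]
Put $r_i=r+iR$. If $\|\sS_{r_i}h^i_{r_i}\|_4\le\epsilon$, then $\|\sS_{r_i}h^{i+1}_{r_i}\|_4\le2\epsilon$, and \eqref{eq:small_data} gives $\|\sS_{r_{i+1}}h^{i+1}_{r_{i+1}}\|_4\le\epsilon$. Starting from $h^0=0$, we conclude that $\|h^J\one_{t\ge r_J}\|_4\le3\epsilon$. At the earlier times we use $\|h^J_t\|_4\le Y^{78}$. Hence $\|h^J\|_4^4\le JRY^{312}+1$.

Now $w-\bar w$ equals $h^J$ from time $r$ until just before the next time at which $f\neq\bar f$. Summing over the at most $Y^{152}$ values of $r$ gives $\|w-\bar w\|_4^4\le Y^{656}$, and the theorem follows.
\end{proof}

\subsection{Stability of the walk}

\begin{cor}\label{co:walk}
Let $t=\max I+1$, and let $R\ge1$ be an integer with $[s,s+R^3]\subset I$. There is $s'\in[s,s+R^3]$ such that
\[
\|P_{s',t}(y,\cdot)-P'_{s',t}(y,\cdot)\|_1\lesssim Y^{201}R^{-1/10}\qquad\text{for all }y\in U_0\;.
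\]
\end{cor}

\begin{proof}
Among $R^2$ consecutive time intervals of length $R$ there is one, say $[s',s'+R)$, on which $\sum w^4\le Y^{800}R^{-2}$. The relative entropy of $a'(z)$ with respect to $a(z)$ is at most $Cw(z)^2$. By the chain rule for entropy and Pinsker's inequality, the square of the left hand side is at most $C\sum_zG'((s',y),z)\,w(z)^2$.

The part of $G'((s',y),\cdot)$ at time lags below $R$ has $\ell^2$ norm at most $R^{1/2}$. By \eqref{eq:interpolation}, the rest has $\ell^2(U)$ norm at most $C\Theta R^{-1/5}$. The Cauchy--Schwarz inequality bounds the sum by $Y^{400}R^{-1/2}+CY^{401}R^{-1/5}$.
\end{proof}

\section{Bounds on the Green function}\label{sec:green}

In this section, $\eta$ is the solution started from $\eta_0=0$.

\subsection{The main bound and a concentration criterion}

By \eqref{eq:LCLT}, we can fix $B\ge1$ such that the kernels $|\nabla^jG|$ at $\beta=0$ are $\frac B2$-admissible.

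\begin{thm}\label{th:green}
If $\beta\le\beta_0$, then the family
\begin{equation}\label{eq:annealed}
\fg^j_{s,t}(x)=\big\|\nabla^jG\big((s,0),(t,x)\big)\big\|_{L^q}\;,\qquad0\le s\le t\;,
\end{equation}
is $B$-admissible.
\end{thm}

The proof is by induction on $t$, the case $t=0$ being clear. Until the end of the section, we fix $N\ge1$ and assume that the bound holds for $t\le N-1$. All times lie in $[0,N]$, and no constant depends on $N$. The next proposition is where moments are gained.

\begin{prop}\label{pr:concentration}
Let $n$ be large, $t=s+n$ and $y\in\Z^d$. Let $\aA$ be an event with $\P(\aA)\ge1/4$. Outside an event of probability $n^{-\Lambda}$, there exist $\xi'\in\aA$ and $s'\in[s,s+n^{1/4}]$ such that the walks built from $\xi$ and $\xi'$ satisfy
\[
\|P_{s',t}(y',\cdot)-P'_{s',t}(y',\cdot)\|_1\le n^{-1/250}\qquad\text{for all }|y'-y|\le n\;.
\]
\end{prop}

\begin{proof}
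Let $L=n^{\sqrt q}$, and let $I$ be the set of positive times in $(s-L,t-1]$. Write $\xi=(\omega,\zeta)$, where $\omega$ is the noise in $I\times\{|x-y|\le3R_0L\}$.

The walks in the statement depend on $\eta(z)$ for $O(n^{d+1})$ points $z$, with times at most $N-1$. By finite speed of propagation, $\zeta$ influences these values only through times at most $s-L$. Let $\zeta'$ be an independent copy of $\zeta$. Apply Lemma~\ref{le:gauss}(1) conditionally on $\omega$, and use \eqref{eq:Malliavin} and the induction hypothesis. This gives
\[
\big\|\eta(z)[\omega,\zeta]-\eta(z)[\omega,\zeta']\big\|_{L^q}^2\lesssim\sum_{k\ge L}k^{\frac1{50}-\frac52}\lesssim L^{-1}\;.
\]
Let $\mathcal E$ be the event that one of these differences exceeds $n^{-2}$. By Markov's inequality, $\P(\mathcal E)\lesssim n^{d+1+2q}L^{-q/2}$, which is at most $n^{-q^{3/2}/3}$.

Let $U=I\times\{|x-y|\le6R_0L\}$. Let $\tT$ be the event that $|\nabla^jG(u,z)|$ is at most $L^{(2d+3)/q}$ times its $L^q$ norm, for $j=0,1$ and all $u,z\in U$. Markov's inequality gives $\P(\tT^c)\lesssim1/L$, so $\P(\aA\cap\tT)\ge1/5$. Applying it twice more, we find a deterministic $\zeta_0$ such that
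\[
\P\big((\omega,\zeta_0)\in\aA\cap\tT\big)\ge\tfrac1{10}\;,\qquad\P(\mathcal E\mid\zeta'=\zeta_0)\le20\,n^{-q^{3/2}/3}\;.
\]
By Lemma~\ref{le:gauss}(2), outside an event of probability $Ce^{-c\log^2n}$ we can write $(\omega,\zeta_0)=\xi'+f$, where $\xi'\in\aA\cap\tT$, $f$ changes only $\omega$, and $\|f\|_2\le\log n$.

The configuration $\xi'$ satisfies \eqref{eq:background} with $\Theta=Bn^{(2d+3)/\sqrt q}$. Since $q$ is large, we have $Y\le n^{10^{-5}}$ in Theorem~\ref{th:stability}. Corollary~\ref{co:walk} with $R=\lfloor n^{1/12}\rfloor$ then compares the walks for $\xi'$ and $(\omega,\zeta_0)$, with error at most $n^{-1/200}$. Outside $\mathcal E$, passing from $(\omega,\zeta_0)$ to $(\omega,\zeta)$ costs a further $O(1/n)$.
\end{proof}

\subsection{Good scales}

In what follows, $C_1$ and $C_2$ are large constants depending only on $p$. The integer $M$ is chosen after them, in the proof of Lemma~\ref{le:consequences}.

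\begin{defn}
Let $u=(s,y)$ and $t=s+n$. The pair $(u,n)$ is good if
\begin{gather}
\disc\big(P_{s,t}(y,y+\cdot),\bar P_{s,t}\big)\le n^{-\gamma}\;,\label{eq:G1}\\
\|P_{s,t}(y,\cdot)-P_{s,t}(y',\cdot)\|_1\le C_1/M\qquad\text{whenever }|y'-y|\le\sqrt n/M\;.\label{eq:G2}
\end{gather}
\end{defn}

\begin{prop}\label{pr:scales}
If $n_0$ is large and $\beta$ is small, then the following hold whenever $n=t-s\ge n_0$.
\begin{enumerate}
\item[(a)] $(u,n)$ is good with probability at least $1-n^{-\Lambda/2}$.
\item[(b)] $\frac12D_0\le V_{s,t}/n\le2D_0$, and the centred third absolute moment of $\bar P_{s,t}$ is at most $C_2n^{3/2}$.
\item[(c)] If $s+n^{1/4}\le r\le t-n^{1/4}$, then
\[
|b_{s,t}-b_{s,r}-b_{r,t}|\le n^{\frac12-\alpha}\;,\qquad|V_{s,t}-V_{s,r}-V_{r,t}|\le n^{1-\alpha}\;.
\]
\item[(d)] $\disc(\bar P_{s,t},\Gamma_{s,t})\le n^{-\alpha}$.
\end{enumerate}
\end{prop}

We first record what the smaller scales tell us about scale $n$. Let $n\ge n_1:=n_0^{1/\delta}$ and $\bar n\in\{n-1,n\}$. Given $u=(s,y)$ and $t=s+n$, let $\gG$ be the event that $((r,y'),k)$ is good whenever
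\[
n^\delta\le k\le\bar n\;,\qquad[r,r+k]\subset[s,t]\;,\qquad|y'-y|\le n^2\;.
\]

\begin{lem}\label{le:consequences}
Suppose that (a)--(d) hold at all scales in $[n_0,\bar n]$. Then $\P(\gG^c)\le n^{-10dq}$. On $\gG$, the following bounds hold for all times in $[s,t]$, all $y',y''$ within distance $n^2/2$ of $y$, and all bounded $g$.
\begin{enumerate}
\item If $n^{2\delta}\le k\le\bar n$ and $\lambda\ge0$, then, with $C$ independent of $C_1$, $C_2$ and $M$,
\begin{equation}\label{eq:tail}
P_{r,r+k}\big(y',\{x:|x-y'-b_{r,r+k}|>\lambda\sqrt k\}\big)\le Ce^{-\lambda/C}\;.
\end{equation}
\item If $1\le k\le n$, then
\begin{equation}\label{eq:regularity}
\|P_{r,r+k}(y',\cdot)-P_{r,r+k}(y'',\cdot)\|_1\lesssim\Big(\frac{|y'-y''|+n^\delta}{\sqrt k}\Big)^{1-\delta}\;.
\end{equation}
\item If $n^{4\delta}\le k\le\bar n$ and $h=P_{r+k,r+k+j}\,g$ with $j\ge k^{1-\kappa}$, then
\begin{equation}\label{eq:normal}
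\Big|P_{r,r+k}h(y')-\sum_x\Gamma_{r,r+k}(x-y')h(x)\Big|\lesssim k^{-d\kappa}\|g\|_\infty\;.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
A union bound gives $\P(\gG^c)\lesssim n^{2d+2-\delta\Lambda/2}$, which suffices since $\Lambda/q$ is large. Below, goodness and oscillations are only used within distance $O(n)$ of $y'$, so the spatial restriction in $\gG$ plays no role.

1. Let $r'=r+k$ and $Z_i=X_i+b_{i,r'}$. There is $\lambda_0\ge2R_0$ such that, from any starting point at a time $i\in[r,r']$,
\[
|Z_{r'}-Z_i|\le\lambda_0\sqrt k\qquad\text{with probability at least }3/4\;.
\]
If $r'-i<n^\delta\le\sqrt k$, this holds by finite speed. Otherwise it follows from (b), Chebyshev's inequality, and \eqref{eq:G1} applied to a cube.

The events for $i$ and $i+1$ intersect, so $|b_{i,r'}-b_{i+1,r'}|\le2\lambda_0\sqrt k+R_0$. The jumps of $Z$ are thus at most $3\lambda_0\sqrt k$. By the strong Markov property, from any starting point the probability that $Z$ ever moves by more than $2\lambda_0\sqrt k$ is at most $\frac{1/4}{3/4}=\frac13$. Iterating, $|Z_{r'}-Z_r|>5j\lambda_0\sqrt k$ has probability at most $3^{-j}$.

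2. Let $n^{2\delta}\le k\le\bar n$ and $\osc_{\sqrt k}(g)\le1$. After subtracting a constant, we have $|g(x)|\lesssim1+|x-y'-b_{r,r+k}|/\sqrt k$. Use \eqref{eq:G2} where this ratio is at most $C\log M$, and \eqref{eq:tail} elsewhere. We obtain
\[
\osc_{\sqrt k/M}(P_{r,r+k}g)\le\frac{C\log M}M\osc_{\sqrt k}(g)\le M^{\delta-1}\osc_{\sqrt k}(g)\;,
\]
where $C$ does not depend on $M$, and the second inequality fixes our choice of $M$.

Now let $k\le n$ be arbitrary and $\varrho=\lceil|y'-y''|+n^\delta\rceil$. Starting from time $r$, apply the last bound on consecutive intervals of lengths $(M\varrho)^2,\dots,(M^J\varrho)^2$, where $J\ge0$ is maximal such that the total length is less than $k$. On the remaining interval, use the maximum principle. This bounds the left hand side of \eqref{eq:regularity} by $2M^{-J(1-\delta)}$, and $M^J\varrho\gtrsim\sqrt k$.

3. By \eqref{eq:G1} and (d), the two measures against which $h$ is summed have discrepancy at most $2k^{-\alpha}$. Take the cube of side $\sqrt k\log k$ centred at $y'+b_{r,r+k}$. Its complement has mass $O(k^{-\alpha})$ under both measures. Cutting it into cubes of diameter at most $\varrho=k^{\frac12-\frac\alpha{2d}}$ bounds the difference by
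\[
C\osc_\varrho(h)+Ck^{-\alpha/2}(\log k)^d\|g\|_\infty\;.
\]
Since $\varrho\ge n^\delta$, the bound \eqref{eq:regularity} gives $\osc_\varrho(h)\lesssim(\varrho/\sqrt j)^{1/2}\|g\|_\infty\le k^{-2d\kappa+\kappa/4}\|g\|_\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:scales}]
At $\beta=0$, all claims hold with room to spare for $n\ge n_0$, by \eqref{eq:LCLT} and Lemma~\ref{le:BE}. Since $|a-p|\le\beta$, they hold deterministically for $n_0\le n\le n_1$ if $\beta$ is small. We may also assume that $|V_{s,t}/n-D_0|\le n_1^{-\alpha}$ in this range. Let $n>n_1$, assume the claims at all smaller scales, and take $\gG$ with $\bar n=n-1$.

\medskip\noindent\textit{Step 1. The averaged law.}
Use \eqref{eq:tail} on $[s+1,t]$ on the event $\gG$, and finite speed on $\gG^c$. The third absolute moment of $\bar P_{s,t}$ about $b_{s+1,t}$, and hence about its mean, is then $O(n^{3/2})$. The constant does not depend on $C_2$, so this proves the second part of (b).

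Divide $[s,t]$ into $J\ge2$ intervals of lengths at least $n^{1/4}$. Write $P_i$ and $\bar P_i$ for the corresponding operators. For a rectangle $A$,
\[
(P_1\cdots P_J-\bar P_1\cdots\bar P_J)\one_A=\sum_iP_1\cdots P_{i-1}(P_i-\bar P_i)\bar P_{i+1}\cdots\bar P_J\one_A\;,
\]
and $\bar P_{i+1}\cdots\bar P_J\one_A$ is an average of translates of $\one_A$. Thus \eqref{eq:G1} gives
\[
\disc(\bar P_{s,t},\bar P_1*\dots*\bar P_J)\le Jn^{-\gamma/4}+\P(\gG^c)\;.
\]
By Rosenthal's inequality, the convolution has centred third moment $O(n^{3/2})$, so Lemma~\ref{le:moments} applies.

Taking $J=2$ proves (c). Halving repeatedly until the lengths fall below $n_1$, we get $|V_{s,t}/n-D_0|\lesssim n_1^{-\alpha}$, which completes (b). Next take $J=\lceil n^{\gamma/8}\rceil$ intervals of nearly equal length. By Lemma~\ref{le:BE}, the convolution is within $O(n^{-\gamma/16})$ of the Gaussian with the same mean and covariance. By Lemma~\ref{le:moments}, these parameters differ from $b_{s,t}$ and $V_{s,t}$ by $O(n^{1/2-\gamma/24})$ and $O(n^{1-\gamma/24})$. Restricting the density to $\Z^d$ costs $O(n^{-1/2})$. This proves (d).

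\medskip\noindent\textit{Step 2. The bound \eqref{eq:G2}.}
Apply Proposition~\ref{pr:concentration} with $\aA=\gG$. For $\xi'\in\gG$, the bound \eqref{eq:normal} with $k=\lfloor n/2\rfloor$, together with (b), gives
\[
\|P'_{s',t}(y',\cdot)-P'_{s',t}(y'',\cdot)\|_1\le C|y'-y''|/\sqrt n+O(n^{-d\kappa})\;,
\]
where $C$ depends only on $D_0$. Each $P_{s,t}(y',\cdot)$ is a mixture of the laws $P_{s',t}(y'',\cdot)$ with $|y''-y'|\le R_0n^{1/4}$. If $C_1\ge2C$, it follows that \eqref{eq:G2} holds with probability at least $1-n^{-\Lambda}$.

\medskip\noindent\textit{Step 3. The bound \eqref{eq:G1}.}
Fix a rectangle $A$, and let $\mathfrak m$ be a median of $Z=P_{s,t}(y,A)$. Apply Proposition~\ref{pr:concentration} with $\aA=\gG\cap\{Z\le\mathfrak m\}$. By the same mixture argument and \eqref{eq:regularity} for $\xi'$, the laws $P_{s,t}(y,\cdot)$ and $P'_{s,t}(y,\cdot)$ are within $n^{-1/250}+n^{-1/5}$ and $n^{-1/5}$ of $P'_{s',t}(y,\cdot)$, respectively. Hence $Z\le\mathfrak m+2n^{-1/250}$ with probability at least $1-n^{-\Lambda}$.

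The lower bound is proved in the same way. Since $0\le Z\le1$, we get $\P(|Z-\E Z|>n^{-\gamma})\le2n^{-\Lambda}$. Rectangles have only $O(n^{2d})$ different traces on the range of the walk, so a union bound proves (a).
\end{proof}

\subsection{A local limit theorem}

From now on, $\gG$ is taken with $\bar n=n$.

\begin{lem}\label{le:local}
Let $n$ be large, and let $z=(t,x)$ with $t=s+n$ and $|x-y|\le n^2/4$. On $\gG$, for $n/2\le k\le n$ and all $y'$, we have $m_k(z)\lesssim n^{5d\delta}$, $|m_k(z)-m_n(z)|\lesssim n^{-\kappa/5}$, and
\[
\big|G\big((t-k,y'),z\big)-m_k(z)\,\Gamma_{t-k,t}(x-y')\big|\lesssim n^{-\frac d2-\frac\kappa5}\;.
\]
\end{lem}

\begin{proof}
Write $g_k=G((t-k,\cdot),z)$, so that $m_k=\|g_k\|_1$. By (b), there is $C_3$ such that $\Gamma_{t-k,t}\le C_3k^{-d/2}$ for $k\ge n_0$. Put
\[
Z_k=\max\big\{1,\;m_k,\;k^{d/2}\|g_k\|_\infty/C_3\big\}\;.
\]
Let $n^{5\delta}\le k\le n$ and $k^{1-\kappa}\le j\le4k^{1-\kappa}$, and set $Z=Z_j\vee Z_{2j}$. Applying \eqref{eq:normal} with $g=g_j$ and $h=g_{2j}$ gives
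\[
g_k(y')=\sum_{y''}\Gamma_{t-k,t-2j}(y''-y')\,g_{2j}(y'')+O\big(k^{-\frac d2-\kappa}Z\big)\;.
\]
By \eqref{eq:tail}, all but $O(k^{-1})$ of the mass of $g_{2j}$ lies where $|x-y''-b_{t-2j,t}|\le\sqrt j\log^2k$. There, by (b) and (c), the Gaussian factor equals $\Gamma_{t-k,t}(x-y')+O(k^{-d/2-\kappa/3})$. Hence
\begin{equation}\label{eq:local_step}
g_k(y')=m_{2j}\,\Gamma_{t-k,t}(x-y')+O\big(k^{-\frac d2-\frac\kappa3}Z\big)\;,\qquad m_k=m_{2j}+O\big(k^{-\frac\kappa4}Z\big)\;.
\end{equation}
The second estimate follows by summing the first over $|x-y'-b_{t-k,t}|\le\sqrt k\log^2k$, and using \eqref{eq:tail} outside this ball.

In particular, $Z_k\le(1+Ck^{-\kappa/4})(Z_j\vee Z_{2j})$, where $2j\le k/2$. We iterate until the index falls below $n^{5\delta}$, where $Z_i\lesssim i^d\le n^{5d\delta}$ because $G\le1$. The product of the factors is bounded, so $Z_k\lesssim n^{5d\delta}$ for all $k\le n$. The lemma follows from \eqref{eq:local_step}, used with the same $j=\lceil n^{1-\kappa}\rceil$ for all $k\in[n/2,n]$.
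\end{proof}

\subsection{Proof of Theorem~\ref{th:green}}

Let $t\le N$, and let $n=t-s$ be large. On $\gG$, Lemma~\ref{le:local} bounds $G(\cdot,z)$ by $Cn^{-d/2+5d\delta}$ at the time lags $n$ and $\lceil n/2\rceil$. The estimate \eqref{eq:regularity} on the first half of $[s,t]$ shows that $\nabla G(u,z)$ gains a factor $Cn^{2\delta-1/2}$. We use \eqref{eq:tail} far from the mean, and $G\le1$ on $\gG^c$. The kernels \eqref{eq:annealed} therefore satisfy
\begin{equation}\label{eq:green_pointwise}
\fg^j_{s,t}(x)\lesssim n^{-\frac{d+j}2+6d\delta}\,\one_{|x-b_{s,t}|\le\sqrt n\log^2n}+n^{-10d}\,\one_{|x|\le R_0n+1}\;.
\end{equation}
Since $6d\delta<1/100$, this gives the required bound for $n\ge n_2$, where $n_2$ depends on neither $N$ nor $\beta$. For $n<n_2$, the bound follows from $|a-p|\le\beta$ and the choice of $B$, once $\beta_0$ is small enough. This closes the induction on $N$. Proposition~\ref{pr:scales} and Lemmas~\ref{le:consequences} and~\ref{le:local} thus hold at all times. \qed

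\section{Convergence of the stochastic objects}\label{sec:convergence}

\subsection{The stationary solution}

\begin{prop}\label{pr:stationary}
The first item of Theorem~\ref{th:main} holds.
\end{prop}

\begin{proof}
We use the coupling argument of \cite{Lig76}. Let $\eta^{(s)}$ be the solution started from $0$ at time $s$. It has mean zero by conservation of mass. By \eqref{eq:Malliavin}, Theorem~\ref{th:green} and Lemma~\ref{le:gauss}(1), it is bounded in $L^q$, and
\[
\var\Big(\sum_xh(x)\eta_t^{(s)}(x)\Big)\lesssim\sum_{k\ge1}\min\big\{\|h\|_2^2,\;k^{-2}\|h\|_1^2\big\}\;.
\]
Let $\Av_R$ denote the average over the sites within $R$ nearest neighbour steps of $0$. It follows that $\E|\Av_R\eta^{(s)}_t|\to0$ as $R\to\infty$, uniformly in $s$ and $t$.

Let $w$ be the difference of two such solutions. By \eqref{eq:difference}, $w_{t+R}=\Pi w_t$, where $\Pi$ is a positive, mass preserving kernel. Its entries are at least $c^R$ between sites at most $R$ steps apart, for some $c\in(0,1)$. Therefore
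\[
|w_{t+R}(0)|=\Pi|w_t|(0)-2\min\{\Pi w_t^+(0),\Pi w_t^-(0)\}\le\Pi|w_t|(0)-c^R\big(\Av_R|w_t|-|\Av_Rw_t|\big)\;.
\]
Translation invariance gives $\E\,\Pi|w_t|(0)=\E|w_t(0)|$, so
\[
\E|w_{t+R}(0)|\le(1-c^R)\,\E|w_t(0)|+c^R\,\E|\Av_Rw_t|\;.
\]
Iterating, and then taking $R$ large, we see that $\eta^{(s)}(z)$ is Cauchy in $L^1$ as $s\to-\infty$, and hence in $L^2$. The limit is an adapted solution, and it is a function of the noise which commutes with space-time shifts. Its law at a fixed time is thus invariant and ergodic.

A solution $\tilde\eta$ started from another invariant measure as in the statement satisfies $\sup_t\E|\Av_R\tilde\eta_t|\to0$, by the ergodic theorem. The same argument then applies to $\tilde\eta-\eta^{(0)}$ and gives uniqueness.
\end{proof}

From now on, $\eta$ is the stationary solution. The bounds in Theorem~\ref{th:green}, Proposition~\ref{pr:scales} and the definition of a good pair are non-strict inequalities. Each involves bounded continuous functions of finitely many values of $\eta$, and their expectations. They therefore pass to the limit, and so do their consequences: Lemmas~\ref{le:consequences} and~\ref{le:local}, and \eqref{eq:green_pointwise}. The identity \eqref{eq:Malliavin} persists because the Malliavin derivative is closed.

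\subsection{The expansion of the Green function}

Write $b_n=b_{0,n}$ and $V_n=V_{0,n}$. In terms of the vector $v$ and matrix $D$ of the next theorem, we set
\[
\scal z=1+|t|^{1/2}+|x-vt|\;.
\]
For $t>0$, let $\Gamma(t,\cdot)$ be the Gaussian density with mean $vt$ and covariance $tD$, and let $\Gamma=0$ for $t\le0$. We write $\nabla\Gamma$ for its continuum gradient, so that $|\nabla\Gamma(z)|\lesssim\scal z^{-d-1}$ on the lattice.

\begin{thm}\label{th:objects}
There are $c\in(0,1)$, $v\in\R^d$, a matrix $\frac12D_0\le D\le2D_0$, and stationary fields $m$ and $\Psi$ such that
\begin{equation}\label{eq:rates}
\frac{\|\phi_n-vn\|_{L^q}}{\sqrt n}+\Big|\frac{V_n}n-D\Big|+\|m_n-m\|_{L^q}+\|\Psi_n-\Psi\|_{L^q}\lesssim n^{-c}\;,
\end{equation}
and
\begin{equation}\label{eq:expansion}
\big\|\nabla G(u,z)+m(z)\Psi(u)\nabla\Gamma(z-u)\big\|_{L^{q/2}}\lesssim\scal{z-u}^{-d-1-c}\;.
\end{equation}
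In particular, $\|\nabla G(u,z)\|_{L^{q/2}}\lesssim\scal{z-u}^{-d-1}$.
\end{thm}

\begin{proof}
By Proposition~\ref{pr:scales}(c), for $n\ge n_0$ the sequence $2^{-i}b_{2^in}$ has a limit within $O(n^{1/2-\alpha})$ of $b_n$. By the same bound, this limit is additive in $n$, so it equals $vn$ for some $v$. In the same way, $V_n=nD+O(n^{1-\alpha})$.

At scale $n$, all quantities in \eqref{eq:objects} are $O(n^d)$, and $\|\one_{\gG^c}\|_{L^q}\le n^{-10d}$. It is therefore enough to work on $\gG$. Lemma~\ref{le:local} shows that $m_n$ converges in $L^q$ at rate $n^{-\kappa/5}$. By \eqref{eq:G1}, \eqref{eq:tail} and Lemma~\ref{le:moments}, on $\gG$ we have $|\phi_k-b_k|\lesssim k^{1/2-\gamma/3}$ for $n/4\le k\le n$ at all relevant points. This gives the bound on $\phi_n$. For $n/4\le k\le n/2$, the Markov property gives
\[
\phi_n(s,\cdot)-\phi_k(s,\cdot)=P_{s,s+k}\,\phi_{n-k}(s+k,\cdot)\;.
\]
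So \eqref{eq:regularity} yields $|\Psi_n(u)-\Psi_k(u)|\lesssim n^{2\delta-\gamma/3}$ on $\gG$. This proves \eqref{eq:rates}.

We turn to \eqref{eq:expansion}, and let $n=t-s$. The bound is clear when $n$ is bounded. If $|x-y-vn|>2\sqrt n\log^2n$, then both terms are $O(\scal{z-u}^{-d-2})$, by \eqref{eq:green_pointwise} and Gaussian decay. In the remaining case, it suffices to gain a power of $n$ over $n^{-(d+1)/2}$.

Let $k=\lceil n^{1-\kappa/5}\rceil$ and $g=G((s+k,\cdot),z)$, so that $G((s,\cdot),z)=P_{s,s+k}g$. On $\gG$, use Lemma~\ref{le:local} at lag $n-k$, and Taylor expand the Gaussian about $y+vk$. For $|y'-y-vk|\le\sqrt k\log^2n$, this gives
\[
g(y')=\text{const}-m_{n-k}(z)\,\nabla\Gamma(n-k,x-y-vk)\cdot y'+O\big(n^{-\frac d2-\frac\kappa5+6d\delta}\big)\;.
\]
At the other reachable sites the remainder is bounded by a power of $n$, and its contribution is negligible by \eqref{eq:tail}. Now apply $\nabla P_{s,s+k}$ at $y$. It kills the constant and turns $y'$ into $\Psi_k(u)$. By \eqref{eq:regularity}, it multiplies the size of the remainder by $Cn^{2\delta}k^{-1/2}$. Hence
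\[
\nabla G(u,z)=-m_{n-k}(z)\Psi_k(u)\nabla\Gamma(n-k,x-y-vk)+O\big(n^{-\frac{d+1}2-\frac\kappa{20}}\big)\;.
\]
The last gradient equals $\nabla\Gamma(z-u)+O(n^{-(d+1)/2}k/n)$, and \eqref{eq:rates} lets us replace $m_{n-k}\Psi_k$ by $m\Psi$.
\end{proof}

The effective noise covariance is defined by
\begin{equation}\label{eq:Sigma}
\Sigma=\int_0^1\Sigma_\theta'\,{\rm d}\theta\;,\qquad\Sigma_\theta'=\E\big[\Psi(0)^T\Sigma_0\Psi^\theta(0)\big]\;.
\end{equation}
We also need to know how $m$ and $\Psi$ depend on the noise.

\begin{lem}\label{le:sensitivity}
Uniformly in $n$,
\begin{equation}\label{eq:sensitivity}
\|\partial_{u'}m_n(u)\|_{L^4}+\|\partial_{u'}\Psi_n(u)\|_{L^4}\lesssim\beta\scal{u-u'}^{-d}\;.
\end{equation}
Moreover, $(m_n-1)/\beta$ and $(\Psi_n-\id)/\beta$ are bounded in $L^4$ and converge in $L^4$ as $n\to\infty$, both uniformly in $\beta\in(0,\beta_0]$.
\end{lem}

\begin{proof}
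By the chain rule and $\sum_\ell F_\ell''=0$, we have
\[
\partial_{u'}m_n(u)=\beta\sum_{s-n\le t<s}\sum_{x,\ell}F_\ell''(\eta(z))\,\partial_{u'}\eta(z)\;m_{n-s+t}(z)\big[G(z+(1,\ell),u)-G(z+(1,0),u)\big]
\]
and
\[
\partial_{u'}(\Psi_n)_{ij}(u)=\beta\sum_{s\le t<s+n}\sum_{x,\ell}F_\ell''(\eta(z))\,\partial_{u'}\eta(z)\;\nabla_iG(u,z)\big[E_{z+(1,\ell)}X^j_{s+n}-E_{z+(1,0)}X^j_{s+n}\big]\;.
\]
The brackets are signed sums of boundedly many entries of $\nabla G$ and of $\Psi_{s+n-t-1}$, respectively. By Theorem~\ref{th:objects} and H\"older's inequality, each summand has $L^4$ norm at most $C\scal{z-u'}^{-d-1}\scal{z-u}^{-d-1}$. Lemma~\ref{le:convolution} then gives \eqref{eq:sensitivity}.

By \eqref{eq:rates}, each summand also converges in $L^4$ as $n\to\infty$, uniformly in $\beta$. Since $d\ge3$, we have $\sum_{u'}\scal{u'}^{-2d}<\infty$. The two variables in the statement are centred, so Lemma~\ref{le:gauss}(1) and dominated convergence give the remaining claims.
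\end{proof}

\subsection{The covariance}

We will use the following fact. A stationary field in $L^r$, $r<\infty$, which is a function of $(\xi,\tilde\xi)$, can be approximated in $L^r$ by stationary fields of finite range of dependence. Indeed, one may condition on the variables in a large box around each point.

\begin{prop}\label{pr:cov}
The asymptotics \eqref{eq:cov_main} hold.
\end{prop}

\begin{proof}
Insert \eqref{eq:Malliavin} and \eqref{eq:expansion} into Lemma~\ref{le:gauss}(3). By Lemma~\ref{le:convolution}, up to an error $O(\scal z^{-d-c})$, the covariance of $\eta(0)$ and $\eta(z)$ is
\[
\int_0^1\sum_u\nabla\Gamma(-u)\cdot\E\big[m(0)\,m^\theta(z)\,\Psi(u)^T\Sigma_0\Psi^\theta(u)\big]\nabla\Gamma(z-u)\,{\rm d}\theta\;.
\]
The expectation is bounded. By finite range approximation in $L^4$ and $\E m=1$, it tends to $\Sigma'_\theta$ when the mutual distances of $0$, $z$ and $u$ tend to infinity.

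The points $u$ within a fixed distance of $0$ or $z$ contribute $O(\scal z^{-d-1})$, whereas $\sum_u|\nabla\Gamma(-u)||\nabla\Gamma(z-u)|\lesssim\scal z^{-d}$. By dominated convergence in $\theta$, the covariance is therefore
\[
\sum_u\nabla\Gamma(-u)\cdot\Sigma\nabla\Gamma(z-u)+o(\scal z^{-d})\;.
\]
In the coordinates $(s,y-vs)$, the function $\nabla\Gamma$ is smooth away from the origin, locally integrable, and parabolically homogeneous of degree $-d-1$. After rescaling by $\scal z$, the sum is a Riemann sum, so it can be replaced by the integral with error $o(\scal z^{-d})$. By Duhamel's formula for \eqref{eq:SHE}, the integral is $\cC(t,x-vt)$.
\end{proof}

\subsection{The fluctuation field}

\begin{prop}\label{pr:clt}
The second item of Theorem~\ref{th:main} holds.
\end{prop}

\begin{proof}
It suffices to consider a finite sum
\[
Z_\eps=\sum_i\sum_x\varphi_{i,\eps}(x)\eta_{T_i}(x)\;,\qquad T_i=\lfloor t_i/\eps^2\rfloor\;,\quad\varphi_{i,\eps}(x)=\eps^{d/2}\varphi_i\big(\eps(x-vT_i)\big)\;.
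\]
Define the deterministic vector field $h_\eps(u)=-\sum_i\int_{\R^d}\varphi_{i,\eps}(x)\nabla\Gamma(T_i-s,x-y)\,{\rm d}x$. We claim that
\begin{equation}\label{eq:derivative_limit}
\sum_u\E\big|\partial_uZ_\eps-\sigma^T\Psi(u)h_\eps(u)\big|^2\to0\;.
\end{equation}

For this we may assume that there is only one index $i$, which we drop. Let $\Delta_n$ be the part of the sum with $T-s=n$. For fixed $n$ we have $\Delta_n=O_n(\eps^2)$, since both terms are controlled by the gradient of $\varphi_\eps$ near $y$. It remains to bound $\Delta_n$ by a summable sequence which does not depend on $\eps$. We start from $\partial_uZ_\eps=\sigma^T\sum_x\varphi_\eps(x)\nabla G(u,(T,x))$ and make three replacements.

First, we replace $\nabla G$ by $-m\Psi\nabla\Gamma$. By \eqref{eq:expansion}, Young's inequality and $\|\varphi_\eps\|_2\lesssim1$, this contributes $O(n^{-1-c})$ to $\Delta_n$.

Second, we replace $m$ by $1$. Lemma~\ref{le:gauss}(1), \eqref{eq:sensitivity} and Lemma~\ref{le:convolution} give
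\[
\Big\|\sum_xg(x)\big(m(T,x)-1\big)\Big\|_{L^4}^2\lesssim\sum_{x,x'}\frac{|g(x)||g(x')|}{(1+|x-x'|)^{d-2}}\;.
\]
Take $g(x)=\varphi_\eps(x)\nabla\Gamma(n,x-y)$, sum over $y$, and use $\Psi\in L^4$. The contribution is at most
\[
C\sum_{x,x'}\frac{|\nabla\Gamma(n,x)||\nabla\Gamma(n,x')|}{(1+|x-x'|)^{d-2}}\lesssim n^{-d/2}\;.
\]

Third, we replace the sum over $x$ by the integral. The error on a unit cell is controlled by the supremum there of $|\varphi_\eps||\nabla^2\Gamma|+|\nabla\varphi_\eps||\nabla\Gamma|$. By Young's inequality, the total error has $\ell^2$ norm in $y$ at most
\[
Cn^{-1}+C\eps n^{-1/2}\min\{1,(\eps^2n)^{-d/4}\}\lesssim n^{-1}\;.
\]
Thus $\Delta_n\lesssim n^{-1-c}+n^{-3/2}$, with constants depending on $\varphi$, and \eqref{eq:derivative_limit} follows.

We have $\|h_\eps\|_\infty\to0$. By Riemann sum approximation, $\|h_\eps\|_2$ is bounded and $\sum_uh_\eps\cdot\Sigma h_\eps$ converges to $S^2=\var\sum_i\uU(t_i,\varphi_i)$. Finite range approximation of the field $\Psi^T\Sigma_0\Psi^\theta$ shows that
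\[
\sum_uh_\eps(u)\cdot\big(\Psi(u)^T\Sigma_0\Psi^\theta(u)-\Sigma'_\theta\big)h_\eps(u)\to0\quad\text{in }L^1\;.
\]
Together with \eqref{eq:derivative_limit}, this gives
\[
S_\eps^2:=\int_0^1\sum_u\partial_uZ_\eps\cdot(\partial_uZ_\eps)^\theta\,{\rm d}\theta\to S^2\quad\text{in }L^1\;.
\]
We conclude by the Malliavin--Stein argument \cite{NP12}. Lemma~\ref{le:gauss}(3) gives $\E[Z_\eps e^{i\lambda Z_\eps}]=i\lambda\E[S_\eps^2e^{i\lambda Z_\eps}]$. So the characteristic function $\chi_\eps$ of $Z_\eps$ satisfies $\chi_\eps'(\lambda)=-\lambda S^2\chi_\eps(\lambda)+o(1)$ locally uniformly, and it converges to $e^{-\lambda^2S^2/2}$.
\end{proof}

\section{The amplitude of the long-range correlations}\label{sec:second}

We now prove Theorem~\ref{th:driven}. The drive affects only the jumps $\pm e_1$, so the coordinates $X^2,\dots,X^d$ have the same law as at $\beta=0$. For $j\ge2$, this gives $D_{jj}=\nu$ and $\Psi e_j=e_j$, and hence $\Sigma e_j=e_j$. The law of $\eta$ is invariant under each reflection $x_j\mapsto-x_j$ with $j\ge2$, so $D$ is diagonal.

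Let $\eta^\circ$ and $G^\circ$ be the solution and the Green function at $\beta=0$. In this section, $\scal z$ is taken with $v=0$. We have
\begin{equation}\label{eq:K_green}
K(z-z')=\sum_u\nabla G^\circ(u,z)\cdot\nabla G^\circ(u,z')\;,\qquad|K(z)|\lesssim\scal z^{-d}\;.
\end{equation}
Since $\nabla G\to\nabla G^\circ$ pointwise as $\beta\to0$, Theorem~\ref{th:green} and Lemma~\ref{le:gauss}(1) show that $\eta(z)\to\eta^\circ(z)$ in $L^2$.

As in \cite{EX20}, we expand the non-linearity in Hermite polynomials of the Gaussian field $\eta^\circ$. Put $c_j=(F*\mu)^{(j)}(0)$, which vanishes for odd $j$. Then
\begin{equation}\label{eq:Hermite}
\begin{split}
A_0(z)&:=\cov\big(F(\eta^\circ(0)),F(\eta^\circ(z))\big)=\sum_{j\ge2}\frac{c_j^2}{j!}K(z)^j\;,\\
A_1(z)&:=\E\big[F'(\eta^\circ(0))F'(\eta^\circ(z))\big]=\sum_{j\ge2}\frac{c_j^2}{(j-1)!}K(z)^{j-1}\;.
\end{split}
\end{equation}
In particular, $|A_0|\lesssim K^2$ and $|A_1|\lesssim|K|$. The infinite sums below, and those in \eqref{eq:Ups_j}, are all dominated by multiples of $\sum_z\scal z^{-2d}$.

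\subsection{The effective noise}

Write $\phi_n$ for its first coordinate $\phi_n^1$. For fixed $n$, as $\beta\to0$,
\begin{equation}\label{eq:phi_first}
\frac{\phi_n(u)}\beta=\sum_{s\le t<s+n}\sum_xG(u,z)F'(\eta(z))\;\longrightarrow\sum_{s\le t<s+n}\sum_xG^\circ(u,z)F'(\eta^\circ(z))\quad\text{in }L^2\;.
\end{equation}
By \eqref{eq:Sigma}, we have $\Sigma_{11}-1=\lim_n\int_0^1\E[\nabla\phi_n\cdot\nabla\phi_n^\theta]\,{\rm d}\theta$. By Lemma~\ref{le:sensitivity}, this convergence is uniform in $\beta$ after division by $\beta^2$, so we may exchange the two limits. The covariance of $\eta^\circ(z)$ and $(\eta^\circ)^\theta(z')$ is $\theta K(z-z')$. Using \eqref{eq:K_green}, we get
\begin{equation}\label{eq:Sigma_second}
\lim_{\beta\to0}\frac{\Sigma_{11}-1}{\beta^2}=\sum_zK(z)\int_0^1\sum_{j\ge2}\frac{c_j^2\,(\theta K(z))^{j-1}}{(j-1)!}\,{\rm d}\theta=\sum_zA_0(z)\;.
\end{equation}

\subsection{The effective diffusivity}

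Let $W_n=\E\big[E_0(X_n^1)^2-\phi_n(0)^2\big]$. By \eqref{eq:rates}, $W_n/n\to D_{11}$. We first show that
\begin{equation}\label{eq:W_uniform}
\beta^{-2}\big(W_n/n-D_{11}\big)\to0\qquad\text{uniformly in }\beta\;.
\end{equation}
Decompose $X_n^1$ into martingale increments and use translation invariance. This gives $W_n=\sum_{r+k=n-1}T_{r,k}$, where $T_{r,k}$ is the expectation of $m_r(0)$ times the variance of $\ell_1+\chi_\ell$ under the law $(a_\ell(0))_\ell$, and $\chi_\ell=\phi_k(1,\ell)-\phi_k(1,0)$.

We have $\sum_\ell a_\ell\ell_1^2=\nu$, $\sum_\ell a_\ell\ell_1=\beta F'(\eta)$, $\E m_r=1$ and $\E\chi_\ell=0$. Hence
\[
T_{r,k}-\nu=2\sum_\ell\ell_1\E\big[(m_ra_\ell-p(\ell))\chi_\ell\big]+\E\bigg[m_r\Big(\sum_\ell a_\ell\chi_\ell^2-\Big(\beta F'(\eta)+\sum_\ell a_\ell\chi_\ell\Big)^2\Big)\bigg]\;.
\]
Each term contains two factors of order $\beta$. By Lemma~\ref{le:sensitivity}, the quantity $\beta^{-2}(T_{r,k}-\nu)$ is bounded and converges as $r,k\to\infty$, uniformly in $\beta$. Averaging over $r$ proves \eqref{eq:W_uniform}.

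We now compute at fixed $n$. Since $p$ is symmetric,
\[
\E E_0(X_n^1)^2=n\nu+2\beta\sum_{0\le t<n}\sum_xx_1\,\E\Big[\big(G(0,z)-p_t(x)\big)F'(\eta(z))\Big]\;.
\]
With $\pi(t,x)=p_{t-1}(x-e_1)-p_{t-1}(x+e_1)$, Duhamel's formula reads
\[
G(0,z)-p_t(x)=\frac\beta2\sum_{0\le s<t}\sum_yG(0,u)F'(\eta(u))\,\pi(z-u)\;.
\]
Therefore
\[
\lim_{\beta\to0}\frac{\E E_0(X^1_n)^2-n\nu}{\beta^2}=\sum_{0\le s<t<n}\sum_{x,y}x_1\,p_s(y)\,(\pi A_1)(z-u)=\sum_{t=1}^{n-1}(n-t)\sum_xx_1(\pi A_1)(t,x)\;,
\]
where we used $\sum_yy_1p_s(y)=0$. By \eqref{eq:phi_first} and \eqref{eq:LCLT}, the limit of $\beta^{-2}\E\phi_n^2$ is at most
\[
C\sum_{0\le t,t'<n}\sum_x\frac{p_{t+t'}(x)}{(1+|x|)^d}\lesssim\sum_{0\le t,t'<n}(1+t+t')^{-5/4}=o(n)\;.
\]
Combining these with \eqref{eq:W_uniform}, we obtain
\begin{equation}\label{eq:D_second}
\lim_{\beta\to0}\frac{D_{11}-\nu}{\beta^2}=\sum_{t\ge1,\,x}x_1\,\pi(t,x)A_1(t,x)\;.
\end{equation}
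Now \eqref{eq:Ups} follows from \eqref{eq:Hermite}, \eqref{eq:Sigma_second} and \eqref{eq:D_second}. The expansion of $\cC$ follows by substituting $\Sigma=D/\nu+(\Sigma_{11}-D_{11}/\nu)e_1e_1^T$ into \eqref{eq:quadrupole}, where the first term contributes nothing.

\subsection{Non-vanishing of the amplitude}\label{sec:nonzero}

If $|K(z)|=K(0)$ for some $z\ne0$, then $\eta^\circ(nz)=\pm\eta^\circ(0)$ for all $n$, which contradicts the decay of $K$. Hence $\varrho=\sup_{z\neq0}|K(z)|/K(0)<1$. The origin appears only in the first sum of \eqref{eq:Ups_j}, so
\begin{equation}\label{eq:Ups_large}
\Ups_j=K(0)^j\big(1+O(j\varrho^{j-2})\big)\;.
\end{equation}
Since $\sum_jc_j^2K(0)^j/j!=\|F\|_{L^2(\mu)}^2$, the quadratic form $\Ups$ is continuous in $L^2(\mu)$. In particular, the set $\{\Ups\neq0\}$ is open.

For $F(u)=\omega^{-2}\cos(\omega u)$, the amplitude $\Ups$ is a positive multiple of $\sum_{j\text{ even}}\omega^{2j}\Ups_j/j!$. By \eqref{eq:Ups_large}, all but finitely many coefficients of this series are positive, so $\Ups>0$ for large $\omega$. On the segment joining any admissible $F$ to this example, $\Ups$ is a non-zero polynomial. This proves density, and completes the proof of Theorem~\ref{th:driven}. \qed

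\medskip
It remains to justify Example~\ref{eg:Burgers}. Put $r=1-\nu\lambda/2$. The spatial Fourier transforms of $K(t,\cdot)$ and $x_1\pi(t,\cdot)$ are $2r^{|t|}/(\nu(1+r))$ and $2\partial_{k_1}(r^{t-1}\sin k_1)$. Using Parseval's identity, summing over $t$ and integrating by parts in $k_1$, we find
\[
\nu^2\Ups_2=\int\bigg[\frac{4(1+r^2)}{(1+r)^3(1-r)}-\cos k_1\Big(\frac{8r}{(1+r)^2(1-r)}-\int_0^r\frac{8s^2\,{\rm d}s}{(1+s)^3(1-s)^2}\Big)\bigg]\frac{{\rm d}k}{(2\pi)^d}\;.
\]
As $r\to1$, the integrand is $\frac{1-\cos k_1}{1-r}+O(|\log(1-r)|)$. By symmetry among the coordinates, $\nu^2\Ups_2=\frac1{d\nu}+O(|\log\nu|)$, which is positive for small $\nu$.

\appendix

\section{Gaussian analysis and normal approximation}

\subsection{Functions of Gaussian variables}

\begin{lem}\label{le:gauss}
Let $Z$ and $Z'$ be functions of the noise which, together with their Malliavin derivatives, are square integrable.
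\begin{enumerate}
\item For $2\le r<\infty$, we have $\|Z-\E Z\|_{L^r}^2\le C_r\sum_u\|\partial_uZ\|_{L^r}^2$.
\item If $A\subset\R^n$ has standard Gaussian measure at least $1/10$, then the set of points at Euclidean distance at least $\lambda$ from $A$ has measure at most $Ce^{-c\lambda^2}$, with universal constants.
\item We have $\E[ZZ^\theta]\ge(\E Z)^2$ for $\theta\in[0,1]$, and
\[
\cov(Z,Z')=\int_0^1\sum_u\E\big[\partial_uZ\cdot(\partial_uZ')^\theta\big]\,{\rm d}\theta\;.
\]
\end{enumerate}
\end{lem}

The first statement is the Maurey--Pisier inequality \cite{Pis86} followed by Minkowski's inequality. The second is Gaussian concentration \cite{Led01}. The third follows from Mehler's formula and the chaos decomposition; see \cite{NP12}.

\subsection{Sums of independent vectors}

Let $v_0$ be the mean of $p$. Since $p$ is aperiodic and finitely supported, Fourier inversion with a shift of contour gives the classical bounds
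\begin{equation}\label{eq:LCLT}
|\nabla^jp_n(x)|\lesssim n^{-\frac{d+j}2}\exp\big(-c|x-v_0n|^2/n\big)\;,\qquad n\ge1\;,\quad j\in\{0,1\}\;.
\end{equation}

\begin{lem}[\cite{Ben05}]\label{le:BE}
Let $Z_1,\dots,Z_J$ be independent centred vectors in $\R^d$ whose sum has an invertible covariance matrix $V$. The law of the sum and the centred Gaussian law with covariance $V$ differ on any convex set by at most $C_d\sum_i\E|V^{-1/2}Z_i|^3$.
\end{lem}

\begin{lem}\label{le:moments}
Suppose that two probability measures on $\R^d$ have centred third absolute moments $O(n^{3/2})$ and discrepancy at most $\epsilon\le1/4$. Then their means differ by $O(\epsilon^{1/3}\sqrt n)$, and their covariances by $O(\epsilon^{1/3}n)$.
\end{lem}

\begin{proof}
Rescale to $n=1$, and centre the first measure. Some cube of bounded size around $0$ has mass at least $3/4$ under the first measure, and so at least $1/2$ under the second. Hence the second mean is bounded.

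Truncate each coordinate at $\pm R$. This changes the first and second moments by $O(1/R)$. The truncated functions $x_i$ and $x_ix_j$ are integrals of indicators of rectangles, with total weight $O(R^2)$. The moments of the two measures thus differ by $O(R^2\epsilon+1/R)$. Take $R=\epsilon^{-1/3}$.
\end{proof}

\subsection{A convolution bound}

\begin{lem}\label{le:convolution}
If $a,b<d+2<a+b$, then $\sum_u\scal{z-u}^{-a}\scal{u}^{-b}\lesssim_{a,b}\scal z^{d+2-a-b}$, uniformly in $v$.
\end{lem}

\begin{proof}
There are $O(R^{d+2})$ lattice points with $\scal u\le R$. Split the sum into the regions $\scal u\le\scal z/2$ and $\scal{z-u}\le\scal z/2$, and the remaining region, where $\scal u$ and $\scal{z-u}$ are comparable. Summing over dyadic shells in each region gives the bound.
\end{proof}

\begin{thebibliography}{DDGLR23}

\bibitem[AL87]{AL87} \textsc{M.~Avellaneda} and \textsc{F.-H.~Lin}. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} \textbf{40} (1987).

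\bibitem[Ben05]{Ben05} \textsc{V.~Bentkus}. A Lyapunov-type bound in $\R^d$. \emph{Theory Probab. Appl.} \textbf{49} (2005).

\bibitem[BK91]{BK91} \textsc{J.~Bricmont} and \textsc{A.~Kupiainen}. Random walks in asymmetric random environments. \emph{Comm. Math. Phys.} \textbf{142} (1991).

\bibitem[BKS85]{BKS85} \textsc{H.~van Beijeren}, \textsc{R.~Kutner}, and \textsc{H.~Spohn}. Excess noise for driven diffusive systems. \emph{Phys. Rev. Lett.} \textbf{54} (1985).

\bibitem[Bou99]{Bou99} \textsc{J.~Bourgain}. Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case. \emph{J. Amer. Math. Soc.} \textbf{12} (1999).

\bibitem[CGT24]{CGT24} \textsc{G.~Cannizzaro}, \textsc{M.~Gubinelli}, and \textsc{F.~Toninelli}. Gaussian fluctuations for the stochastic Burgers equation in dimension $d\ge2$. \emph{Comm. Math. Phys.} \textbf{405} (2024). arXiv:2304.05730.

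\bibitem[CH02]{CH02} \textsc{P.~Carmona} and \textsc{Y.~Hu}. On the partition function of a directed polymer in a Gaussian random environment. \emph{Probab. Theory Relat. Fields} \textbf{124} (2002).

\bibitem[CKM26]{CKM26} \textsc{G.~Cannizzaro}, \textsc{T.~Klose}, and \textsc{Q.~Moulard}. Superdiffusive central limit theorem for a class of driven diffusive systems at the critical dimension. arXiv:2601.05945 (2026).

\bibitem[CLO01]{CLO01} \textsc{C.-C.~Chang}, \textsc{C.~Landim}, and \textsc{S.~Olla}. Equilibrium fluctuations of asymmetric simple exclusion processes in dimension $d\ge3$. \emph{Probab. Theory Relat. Fields} \textbf{119} (2001).

\bibitem[DDGLR23]{DDGLR23} \textsc{T.~D.~Drivas}, \textsc{A.~Dunlap}, \textsc{C.~Graham}, \textsc{J.~La}, and \textsc{L.~Ryzhik}. Invariant measures for stochastic conservation laws on the line. \emph{Nonlinearity} \textbf{36} (2023).

\bibitem[EX20]{EX20} \textsc{D.~Erhard} and \textsc{W.~Xu}. Weak universality of $\Phi^4_3$: polynomial potential and general smoothing mechanism. arXiv preprint (2020).

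\bibitem[GLMS90]{GLMS90} \textsc{P.~L.~Garrido}, \textsc{J.~L.~Lebowitz}, \textsc{C.~Maes}, and \textsc{H.~Spohn}. Long-range correlations for conservative dynamics. \emph{Phys. Rev. A} \textbf{42} (1990).

\bibitem[GLS90]{GLS90} \textsc{G.~Grinstein}, \textsc{D.-H.~Lee}, and \textsc{S.~Sachdev}. Conservation laws, anisotropy, and ``self-organized criticality'' in noisy nonequilibrium systems. \emph{Phys. Rev. Lett.} \textbf{64} (1990).

\bibitem[GO11]{GO11} \textsc{A.~Gloria} and \textsc{F.~Otto}. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} \textbf{39} (2011).

\bibitem[HQ18]{HQ18} \textsc{M.~Hairer} and \textsc{J.~Quastel}. A class of growth models rescaling to KPZ. \emph{Forum Math. Pi} \textbf{6} (2018).

\bibitem[KLS84]{KLS84} \textsc{S.~Katz}, \textsc{J.~L.~Lebowitz}, and \textsc{H.~Spohn}. Nonequilibrium steady states of stochastic lattice gas models of fast ionic conductors. \emph{J. Stat. Phys.} \textbf{34} (1984).

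\bibitem[Led01]{Led01} \textsc{M.~Ledoux}. \emph{The Concentration of Measure Phenomenon}. Amer. Math. Soc., 2001.

\bibitem[Lig76]{Lig76} \textsc{T.~M.~Liggett}. Coupling the simple exclusion process. \emph{Ann. Probab.} \textbf{4} (1976).

\bibitem[LY97]{LY97} \textsc{C.~Landim} and \textsc{H.-T.~Yau}. Fluctuation-dissipation equation of asymmetric simple exclusion processes. \emph{Probab. Theory Relat. Fields} \textbf{108} (1997).

\bibitem[MO16]{MO16} \textsc{J.-C.~Mourrat} and \textsc{F.~Otto}. Correlation structure of the corrector in stochastic homogenization. \emph{Ann. Probab.} \textbf{44} (2016).

\bibitem[MR91]{MR91} \textsc{C.~Maes} and \textsc{F.~Redig}. Anisotropic perturbations of the simple symmetric exclusion process: long range correlations. \emph{J. Physique I} \textbf{1} (1991).

\bibitem[NP12]{NP12} \textsc{I.~Nourdin} and \textsc{G.~Peccati}. \emph{Normal Approximations with Malliavin Calculus}. Cambridge University Press, 2012.

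\bibitem[NS97]{NS97} \textsc{A.~Naddaf} and \textsc{T.~Spencer}. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.} \textbf{183} (1997).

\bibitem[Pis86]{Pis86} \textsc{G.~Pisier}. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Math. 1206. Springer, 1986.

\bibitem[SZ06]{SZ06} \textsc{A.-S.~Sznitman} and \textsc{O.~Zeitouni}. An invariance principle for isotropic diffusions in random environment. \emph{Invent. Math.} \textbf{164} (2006).

\bibitem[ZWLV88]{ZWLV88} \textsc{M.~Q.~Zhang}, \textsc{J.-S.~Wang}, \textsc{J.~L.~Lebowitz}, and \textsc{J.~L.~Vall\'es}. Power law decay of correlations in stationary nonequilibrium lattice gases with conservative dynamics. \emph{J. Stat. Phys.} \textbf{52} (1988).

\end{thebibliography}

\end{document}
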